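\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\Wr}{Wr}
\renewcommand{\Re}{\operatorname{Re}}

\title[Electrostatic partners and minimal surfaces]{Electrostatic partners and the genus of embedded minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Minimal surfaces; Hoffman--Meeks conjecture; Electrostatic model; Vector equilibrium; Wronskian}
\subjclass[2020]{Primary: 53A10; Secondary: 30C15; 31A15}

\begin{document}

\begin{abstract}
The Hoffman--Meeks conjecture predicts a complete embedded minimal surface in $\R^3$ of finite total curvature, with genus $g$ and $r\ge3$ ends, whenever $g\ge r-2$. We prove that one exists for every $g>(r-1)(r-2)/2$. Thus, for each number of ends, all but finitely many genera occur. The surfaces come from Traizet's gluing theorem, whose balancing equations we treat as a vector equilibrium between polynomials and their electrostatic partners. We determine exactly for which numbers of necks the hypotheses of that theorem can be met. Finally, by exchanging a polynomial for its function of the second kind, we show that for every $r\ge5$ and every large $g$ the surface can be chosen to have no symmetries.
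\end{abstract}

\maketitle

\section{Introduction}

Seen from a great distance, a catenoid looks like two copies of a plane joined at one point. The next simplest picture of this kind has three planes, joined at the zeros of
$$
P_1(z)=z\qquad\text{and}\qquad P_2(z)=z^n-1,
$$
respectively. It is a limit of embedded minimal surfaces of genus $n-1$ with three ends, see \cite{HK,Tr02}. The position of the junctions has an explanation of the sort that Stieltjes \cite{St} gave for the zeros of the classical polynomials. They are in equilibrium if the zeros of $P_2$ repel each other and are attracted, with the right strength, by the zero of $P_1$.

In this paper a \emph{surface} is a connected, complete, embedded minimal surface in $\R^3$ of finite total curvature. The only ones with fewer than three ends are the plane and the catenoid \cite{Sch}. According to the \emph{Hoffman--Meeks conjecture} (see \cite{HK,MP}), a surface of genus $g$ with $r\ge3$ ends exists if and only if $g\ge r-2$. On the side of non-existence, Meeks, P\'erez and Ros \cite{MPR} bounded $r$ in terms of $g$.

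On the side of existence, the case $r=3$ was settled by Costa \cite{Co} and by Hoffman and Meeks \cite{HM}. Wohlgemuth \cite{Wo} found examples with four ends. Weber and Wolf \cite{WW} reached $r=g+2$ for odd $g$, with embeddedness proved outside a compact set. Kapouleas \cite{Ka} and Traizet \cite{Tr02} obtained embedded examples with any number of ends. Their families with many ends have a rotational symmetry of high order, to which the genus is tied. Traizet also answered a question from \cite{HK} with a surface of genus $45$ and five ends that has no symmetries; further examples, partly numerical, are in \cite{Tr08}. These results leave a basic question: \emph{given $r$, do all sufficiently large genera occur?} To our knowledge, the answer was not known for any $r\ge5$.

Our goal is to answer it affirmatively for every $r$, with the explicit range
\begin{equation}\label{range}
g>\frac{(r-1)(r-2)}2 .
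\end{equation}
This falls short of the whole conjecture: we prove nothing about existence or non-existence outside \eqref{range}.

Traizet \cite{Tr02} reduced the construction of surfaces close to a multiple plane to an algebraic problem. One has to find a nondegenerate equilibrium of several layers of charges, in which each layer repels itself and attracts its neighbors. Because of the attraction, minimizing the energy gives no solution. Solutions have come from symmetry, perturbation or computation.

The same interaction appears in the work of Mart\'{\i}nez-Finkelshtein, Orive and S\'anchez-Lara \cite{MOS} on multiple orthogonal polynomials. They attach to a polynomial $P$ its \emph{electrostatic partner}, a weighted Wronskian of $P$ and its function of the second kind. The zeros of the partner are the attracting charges that hold the zeros of $P$ in place. For multiple orthogonal polynomials, the two sets together form a vector equilibrium with interaction parameter $-1/2$.

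We use this idea in two ways. First, we regard the layers as one vector equilibrium and vary its parameters. Changing the sign of every other charge turns $-1/2$ into $+1/2$. There Stieltjes' argument finds all the solutions, and the conclusion carries back to generic attracting charges. Second, we use the Wronskian itself. A polynomial and its function of the second kind have the same partner, so one can be exchanged for the other without disturbing the remaining layers. This converts a small perturbation that violates embeddedness into a large layer that respects it.

Several other ingredients have a history. The convexity argument for arrangements of hyperplanes is due to Varchenko \cite{Va}. The exchange of two polynomial solutions is the reproduction procedure of \cite{SV,MV}. Encoding the layers by polynomials, varying the neck sizes analytically and adding a layer of small necks are devices of Traizet \cite{Tr02,Tr08}. Chen and Freese \cite{CF} related Heine--Stieltjes polynomials to periodic minimal surfaces.

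The main statements can be found as follows:
\begin{itemize}
\item Traizet's theorem, which we use without proof, is Theorem~\ref{thm:T}.
\item Existence in the range \eqref{range} is Theorem~\ref{thm:genus}. It rests on an exact count of equilibria (Proposition~\ref{prop:count}).
\item Theorem~\ref{thm:types} describes all the numbers of necks to which Traizet's theorem applies, for four or more ends.
\item The exchange is carried out in Proposition~\ref{prop:exchange}. It yields surfaces without symmetries for all $r\ge5$ and all large $g$ (Theorem~\ref{thm:asym}).
\item Section~\ref{sec:ex} contains examples, and Appendix~\ref{app} a perturbation lemma.
\end{itemize}

\section{Electrostatics of catenoidal necks}

\subsection{Layers of point charges}

A \emph{type} is a vector $\bm n=(n_1,\dots,n_N)$ of positive integers, $N\ge2$, and $|\bm n|:=n_1+\dots+n_N$. A \emph{configuration} of this type consists of $N$ \emph{layers} $\{p_{k,1},\dots,p_{k,n_k}\}\subset\C$, such that points in the same or in adjacent layers are distinct. The points of layer $k$ carry a charge $c_k\in\C\setminus\{0\}$. We write
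$$
P_k(z):=\prod_{i=1}^{n_k}(z-p_{k,i}),\qquad P_0=P_{N+1}:=1,\qquad c_0=c_{N+1}:=0 .
$$
The \emph{energy} is the multivalued function
$$
E:=\sum_{k=1}^N2c_k^2\sum_{i<j}\log(p_{k,i}-p_{k,j})-\sum_{k=1}^{N-1}c_kc_{k+1}\sum_{i,j}\log(p_{k,i}-p_{k+1,j}).
$$
For $N=2$ and $c_1=c_2=1$, $-\Re E$ is the vector energy of \cite{MOS} with interaction parameter $-1/2$ and no external field. The \emph{forces} are
\begin{equation}\label{force}
F_{k,i}:=\frac{\partial E}{\partial p_{k,i}}
=c_k\left(c_k\frac{P_k''}{P_k'}-c_{k-1}\frac{P_{k-1}'}{P_{k-1}}-c_{k+1}\frac{P_{k+1}'}{P_{k+1}}\right)(p_{k,i}).
\end{equation}
The behavior of $E$ under translations and dilations gives
\begin{equation}\label{virial}
\sum_{k,i}F_{k,i}=0,\qquad \sum_{k,i}p_{k,i}F_{k,i}=W(c),
\end{equation}
where
$$
W(c):=\sum_{k=1}^Nn_k(n_k-1)c_k^2-\sum_{k=1}^{N-1}n_kn_{k+1}c_kc_{k+1}.
$$

\begin{definition}
A configuration is \emph{balanced} if all its forces vanish. It is then \emph{nondegenerate} if the Hessian of $E$ has rank $|\bm n|-2$.
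\end{definition}

Fix two points of a configuration at different positions. We call them \emph{pins}, and the other points \emph{free}. The \emph{pinned system} consists of the equations $F_{k,i}=0$ at the free points. A solution is \emph{regular} if the Jacobian with respect to the free points is invertible.

\begin{lem}\label{lem:pin}
If $W(c)=0$, every solution of the pinned system is balanced. It is nondegenerate if and only if it is regular.
\end{lem}

\begin{proof}
By \eqref{virial}, the forces at the pins satisfy a homogeneous linear system with nonzero determinant, so they vanish. Differentiating \eqref{virial} at a balanced configuration shows that the Hessian annihilates the vectors $(1,\dots,1)$ and $(p_{k,i})$. The vectors vanishing at the pins form a complement to their span. As the Hessian is symmetric, its rank equals the rank of its restriction, as a bilinear form, to this complement.
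\end{proof}

\subsection{From equilibria to surfaces}

Put $m_k:=n_kc_k$, $m_0=m_{N+1}:=0$, and $Q_k:=m_{k-1}-m_k$. Then
\begin{equation}\label{Wm}
W=\frac12\sum_{k=1}^{N+1}Q_k^2-\sum_{k=1}^N\frac{m_k^2}{n_k}.
\end{equation}
The open convex cone
$$
\CC:=\{c\in\R^N:\ Q_1<Q_2<\dots<Q_{N+1}\}
$$
consists of the charges for which $m_0,\dots,m_{N+1}$ is strictly concave. In particular, all $c_k$ are positive on $\CC$.

\begin{definition}
A configuration is \emph{admissible} if it is balanced and nondegenerate, $c\in\CC$, and $\nabla W(c)\ne0$.
\end{definition}

\begin{thm}[Traizet \cite{Tr02}]\label{thm:T}
For every admissible configuration there is a family $M_t$, $0<t<t_0$, of complete embedded minimal surfaces of finite total curvature, with genus $|\bm n|-N$ and $N+1$ horizontal ends. Each $M_t$ consists of $N+1$ sheets, one for each end, and sheets $k$ and $k+1$ are joined by $n_k$ necks. With a suitable scaling, as $t\to0$ the sheets tend to the horizontal plane $\C$ and these necks shrink to the points $p_{k,i}$. After magnification, each neck converges to a catenoid with vertical axis.
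\end{thm}

Up to a common factor, the $c_k$ are the limiting sizes of the necks and the $Q_k$ are the limiting logarithmic growths of the ends.

\subsection{The electrostatic partner}

Let $S_k:=P_{k-1}^{c_{k-1}/c_k}P_{k+1}^{c_{k+1}/c_k}$, with any local choice of branches. By \eqref{force},
\begin{equation}\label{res}
\operatorname*{res}_{z=p_{k,i}}\frac{S_k}{P_k^2}
=\frac{S_k}{(P_k')^2}\left(\frac{S_k'}{S_k}-\frac{P_k''}{P_k'}\right)(p_{k,i})
=-\frac{S_k(p_{k,i})}{c_k^2P_k'(p_{k,i})^2}\,F_{k,i}.
\end{equation}
Hence the forces on layer $k$ vanish exactly when $q_k:=P_k\int S_kP_k^{-2}\,dz$ is free of logarithms at the zeros of $P_k$. With $\Wr[f,h]:=fh'-f'h$, we have
$$
\Wr[P_k,q_k]=S_k .
$$
In the language of \cite{MOS}, $q_k$ plays the role of the function of the second kind of $P_k$, and the two adjacent layers make up its electrostatic partner.

\section{From repelling to attracting layers}\label{sec:repel}

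In this section $N\ge3$ and
\begin{equation}\label{type}
\bm n=(1,2,n_3,\dots,n_N),\qquad n_k\ge2\ \text{ for } 2\le k<N .
\end{equation}
We pin the second layer at $\pm1$. The \emph{reduced system}
\begin{equation}\label{red}
P_2(z)=z^2-1,\qquad F_{k,i}=0\quad(k\ge3)
\end{equation}
is the pinned system of the layers $2,\dots,N$. It involves only $c':=(c_2,\dots,c_N)$, and these charges are subject to no relation. Indeed, $W$ is affine in $c_1$ with $\partial W/\partial c_1=-2c_2\neq0$. We always complete a solution of \eqref{red} by taking $P_1(z)=z$ and the value of $c_1$ for which $W(c)=0$.

\begin{lem}\label{lem:complete}
A regular solution of \eqref{red} with $c\in\CC$ gives an admissible configuration.
\end{lem}

\begin{proof}
The force at the point $p$ of the first layer is $-2c_1c_2p/(p^2-1)$, which has a simple zero at $p=0$. This point interacts only with the pins. The full pinned system therefore has a block diagonal, invertible Jacobian, and Lemma~\ref{lem:pin} applies. We have already seen that $\nabla W\ne0$.
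\end{proof}

\begin{prop}\label{prop:count}
There is a proper algebraic subset $\Sigma=\Sigma_{\bm n}\subset\C^{N-1}$ such that, for $c'\notin\Sigma$, system \eqref{red} has exactly
\begin{equation}\label{D}
D(\bm n):=\prod_{k=2}^{N-1}\binom{n_k+n_{k+1}-2}{n_{k+1}}\ge1
\end{equation}
solutions $(P_3,\dots,P_N)$. All of them are regular, and in all of them each $P_k'$ has only simple zeros.
\end{prop}

\begin{proof}
Suppose first that $c'$ belongs to
$$
\mathcal R:=\{c'\in\R^{N-1}:\ c_kc_{k+1}<0\ \text{ for } 2\le k<N\}.
$$
Consider only the layers $2,\dots,N$, and call two points neighbors if they lie in the same or in adjacent layers. The force at a free point $x$ is $\sum_yw_{xy}/(x-y)$, where $y$ runs over the neighbors of $x$ and $w_{xy}=w_{yx}>0$.

Take any complex solution. If a free point $x$ were a vertex of the convex hull of all the points, the numbers $x-y$ would lie in an open half-plane bounded by a line through $0$. So would their reciprocals, and the force could not vanish. Hence the hull is $[-1,1]$ and the solution is real. By Rolle's theorem, each $P_k'$ has simple zeros. The Jacobian is the matrix of the quadratic form
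\begin{equation}\label{hess}
-\sum_{\{x,y\}}w_{xy}\frac{(v_x-v_y)^2}{(x-y)^2},\qquad v=0\text{ at the pins}.
\end{equation}
It is negative definite, because a chain of neighbors joins every point to a pin.

Every free point has neighbors on both sides. Applying this in turn to the extreme points of the layers $N,N-1,\dots,3$, we see that layer $k+1$ lies between the extreme points of layer $k$. So a solution determines, for each $k$, a distribution of $n_{k+1}$ points among the $n_k-1$ gaps of layer $k$. There are $D(\bm n)$ choices of these distributions.

Number the points of each layer in increasing order. Each choice then defines a nonempty bounded open convex polytope, on whose boundary two neighbors collide. The function $-\sum w_{xy}\log|x-y|$ is strictly convex there by \eqref{hess}, and tends to $+\infty$ at the boundary. It has exactly one critical point. This proves all the assertions for $c'\in\mathcal R$.

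By elimination of quantifiers over $\C$ (Chevalley's theorem), the set of $c'\in(\C\setminus\{0\})^{N-1}$ for which the assertions hold is constructible. It contains $\mathcal R$, which is Zariski dense in $\C^{N-1}$. Hence it contains a nonempty Zariski open set.
\end{proof}

\begin{thm}\label{thm:genus}
For all integers $r\ge3$ and $g>(r-1)(r-2)/2$ there is a complete embedded minimal surface in $\R^3$ of finite total curvature, with genus $g$ and $r$ ends.
\end{thm}

\begin{proof}
For $r=3$ this is in \cite{HM}. Let $N=r-1\ge3$ and
$$
\bm n=(1,2,\dots,N-1,n),\qquad n:=N+g-\frac{N(N-1)}2>N,
$$
so that $|\bm n|-N=g$. The choices $m_k=k$ and $m_k=1$, $1\le k\le N$, both lie in the closure of $\CC$. By \eqref{Wm}, the corresponding values of $W$ are
$$
N-\frac{N^2}n>0\qquad\text{and}\qquad 1-\sum_{k=1}^N\frac1{n_k}<0 .
$$
Thus $W$ takes both signs on $\CC$, and vanishes at some $c\in\CC$. Moving $c'$ slightly in $\R^{N-1}$ and recomputing $c_1$, we may assume that $c'\notin\Sigma$. Now apply Proposition~\ref{prop:count}, Lemma~\ref{lem:complete} and Theorem~\ref{thm:T}.
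\end{proof}

No other genus can be obtained from Theorem~\ref{thm:T}. A quadratic bound of this kind goes back to \cite{Tr02}, and we claim no novelty for it.

\begin{prop}
For any type, if $W$ vanishes at a point of $\CC$, then $|\bm n|-N>N(N-1)/2$.
\end{prop}

\begin{proof}
Consider the Euclidean norm $\|m\|^2:=\frac12\sum Q_k^2$. A strictly concave $m$ is a combination, with positive coefficients, of the $N$ independent sequences $T_j(k):=\min(j,k)\,(N+1-\max(j,k))$. They satisfy
$$
\|T_j\|^2=\sum_kT_j(k)=\tfrac12\,j(N+1-j)(N+1)\ge\theta:=\tfrac12N(N+1).
$$
The strict triangle inequality gives $\sqrt\theta\,\|m\|<\sum m_k$. By the Cauchy--Schwarz inequality and \eqref{Wm}, $(\sum m_k)^2\le|\bm n|\sum m_k^2/n_k=|\bm n|\,\|m\|^2$. Hence $|\bm n|>\theta$.
\end{proof}

\section{The general case}

For types other than \eqref{type}, the relation $W=0$ cannot be absorbed by a spare charge, and it has no solution with all layers repelling. We work instead near a complex point of the quadric at which one charge vanishes.

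\begin{thm}\label{thm:types}
Let $N\ge3$. An admissible configuration of type $\bm n$ exists if and only if
\begin{enumerate}
\item[a)] $n_k\ge2$ for $1<k<N$, and
\item[b)] the quadratic form $W$ takes both signs on $\CC$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Necessity.} Condition b) follows from $W(c)=0$ and $\nabla W(c)\ne0$. Suppose that an interior layer $k$ consists of one point, and dilate the layers above it about that point. The forces on all layers other than $k$ remain zero. By \eqref{virial}, so does the remaining force. This motion fixes the layers $k-1$ and $k$, so it gives a third independent vector in the kernel of the Hessian.

\emph{Sufficiency.} For $\bm n=(1,n,1)$ we have $W=m_2\big((n-1)c_2-m_1-m_3\big)$. This is negative on $\CC$, where $2m_1>m_2$ and $2m_3>m_2$. Hence, reversing the order of the layers if necessary, we may assume $n_3\ge2$.

We prove the following statement by induction on $M=3,\dots,N$.
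\begin{itemize}
\item[$(*)$] The type $(n_1,\dots,n_M)$ has a nondegenerate balanced configuration, with complex charges, at which $\nabla W\ne0$ and $P_M'$ has only simple zeros.
\end{itemize}

\emph{Step 1: three layers.} Write the type as $(a,n,b)$, and split $n=s_++s_-$ with $s_\pm\ge1$. Take $c_3=1$ and $c_2=\tau$ small. Pin two points of the third layer at $\pm1$. Write $s_\pm$ points of the second layer as $\pm1+\tau\zeta_{\pm,i}$. In both cases below, the force at such a point has the form
$$
2\tau\sum_{j\ne i}\frac1{\zeta_{\pm,i}-\zeta_{\pm,j}}-h_\pm(\zeta_{\pm,i})+O(\tau),
$$
as required in Lemma~\ref{lem:cluster}. The role of $G$ in that lemma is played by the forces at the other free points. At $\tau=0$, the $b-2$ free points of the third layer feel only each other and the pins. As in \eqref{hess}, strict convexity gives them a regular equilibrium in $(-1,1)$.

Suppose $a=1$, and let $x$ be the point of the first layer. The equation $W=0$ gives $c_1=\mu(\tau)/\tau$, where $\mu$ is a polynomial and $\mu(0)=b(b-1)/n\ne0$. Also $\partial W/\partial c_1=-n\tau\ne0$. Here
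$$
h_\pm(\zeta)=\frac1\zeta+\frac{\mu(0)}{\pm1-x},
$$
which has a simple zero. At $\tau=0$ the force at $x$ is
$$
-\mu(0)\left(\frac{s_+}{x-1}+\frac{s_-}{x+1}\right),
$$
and it has a simple zero in $(-1,1)$.

Suppose $a\ge2$. The equation $W=0$ has a holomorphic solution $c_1(\tau)$ with
$$
\gamma:=c_1(0)=\mathrm i\sqrt{\frac{b(b-1)}{a(a-1)}},
$$
along which $\partial W/\partial c_1\ne0$. Write two points of the first layer as $\pm1+\tau d_\pm$, with unknown $d_\pm\neq0$. Now
$$
h_\pm(\zeta)=\frac1\zeta+\frac{\gamma}{\zeta-d_\pm}
$$
has the simple zero $d_\pm/(1+\gamma)$. At $\tau=0$, the other $a-2$ points of the first layer have a regular equilibrium in $(-1,1)$, as before. With each $\zeta_{\pm,i}$ at the zero of $h_\pm$, the two remaining equations become
$$
2\gamma^2\sum_{x\ne\pm1}\frac1{\pm1-x}=\frac{(1+\gamma)s_\pm}{d_\pm}.
$$
For each sign, the sum is over the other $a-1$ limit points of the first layer. Its terms have one sign, so the equation determines $d_\pm$ as a simple root.

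In both cases the limiting Jacobian is block triangular and invertible. Lemmas~\ref{lem:cluster} and~\ref{lem:pin} give a nondegenerate balanced configuration for small $\tau\ne0$. Since $P_3$ is close to a polynomial with simple real zeros, $P_3'$ has simple zeros.

\emph{Step 2: one more layer.} Assume $(*)$ for some $M<N$. Since $n_M\ge2$, $P_M'$ has a simple zero. Since $\nabla W\ne0$, the old charges extend to holomorphic functions of $\tau$ that satisfy, with $c_{M+1}=\tau$, the equation $W=0$ of the longer type. Corollary~\ref{cor:light} and Lemma~\ref{lem:pin} give $(*)$ for $M+1$.

\emph{Step 3: return to real charges.} In the variables $m_k$, the matrix of $W$ is tridiagonal, with diagonal entries $\delta_k=1-1/n_k$ and off-diagonal entries $-1/2$. Its rank is at least $N-1$. If $N=3$, its determinant is $\delta_1\delta_2\delta_3-(\delta_1+\delta_3)/4$, with $\delta_3>0$. Were this zero, we would have $\delta_1>0$ and
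$$
W=\delta_1\Big(m_1-\frac{m_2}{2\delta_1}\Big)^2+\delta_3\Big(m_3-\frac{m_2}{2\delta_3}\Big)^2,
$$
against b). So the rank is always at least $3$, and the quadric $\mathcal Q:=\{W=0\}\subset\C^N$ is irreducible.

Let $\mathcal Q^*\subset\mathcal Q$ be the set of charges of nondegenerate balanced configurations. It is constructible, and nonempty by $(*)$. It is open in the Euclidean topology of $\mathcal Q$, by Lemma~\ref{lem:pin} and the implicit function theorem. Hence it contains a nonempty Zariski open subset of $\mathcal Q$.

By b), the restriction of $W$ to some segment in $\CC$ changes sign. Having degree at most two, it has a simple zero. Near that point, $\mathcal Q\cap\CC$ is a real hypersurface on which $\nabla W\ne0$. This hypersurface is Zariski dense in $\mathcal Q$, so it meets $\mathcal Q^*$.
\end{proof}

\section{The function of the second kind and surfaces without symmetries}

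We return to the types \eqref{type}. Invariance under a reflection is not an algebraic condition over $\C$, so its absence cannot be carried from one region of charges to another. We need to break the symmetry while staying in $\CC$.

\subsection{The exchange}

If $c_{N-1}/c_N$ is a positive integer, the partner $S_N$ of the last layer is a polynomial. When that layer is in equilibrium, so is its function of the second kind.

\begin{prop}\label{prop:exchange}
Let $c_{N-1}=e\,c_N$ with $e\in\N$, and take a regular solution of \eqref{red}. Write $A=P_{N-1}$, $R=P_N$, $a=\deg A$, $\nu=\deg R$, and suppose that
$$
n:=ea+1-\nu>\nu .
$$
Then there is a monic polynomial $Y$ of degree $n$ such that
\begin{equation}\label{wr}
\Wr[R,Y]=(n-\nu)A^e,
\end{equation}
and such that replacing $R$ by $Y$ gives a solution $p^*$ of the reduced system of type $(n_1,\dots,n_{N-1},n)$. Moreover, $p^*$ is the limit, as $\delta\to0$, $\delta\ne0$, of isolated solutions with charges $(c_2,\dots,c_{N-1},c_N+\delta)$.
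\end{prop}

\begin{proof}
\emph{A curve of solutions.} By \eqref{res}, $A^e/R^2$ has a rational primitive with simple poles. Hence
$$
Y_s:=R\left((n-\nu)\int\frac{A^e}{R^2}\,dz+s\right),\qquad s\in\C,
$$
is a monic polynomial of degree $n$ satisfying \eqref{wr}. Let $\rho(s):=\prod_{A(x)=0}Y_s(x)$, a polynomial of degree $a$.

Suppose $\rho(s)\ne0$. By \eqref{wr}, the zeros of $Y_s$ are simple. Since $(R/Y_s)'=-(n-\nu)A^e/Y_s^2$ has no residues, the forces at these zeros vanish. At the zeros of $A$, \eqref{wr} gives $Y_s'/Y_s=R'/R$, so the forces on layer $N-1$ do not change when $Y_s$ replaces $R$. We obtain a curve $p(s)$ of solutions, whose tangent is nonzero because $\partial_sY_s=R$.

If $Y_s$ vanishes at a zero of $A$, it does so to order $e+1$. As $(e+1)a>n$, this cannot happen at all the zeros of $A$ for the same $s$. So $\rho$ has at least two distinct zeros, and $\rho'/\rho$ has a finite zero $s_*$. We take $Y=Y_{s_*}$ and $p^*=p(s_*)$.

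\emph{The kernel of the Jacobian at $p^*$ is tangent to the curve.} Move the free points with a velocity in this kernel, so that their forces are $O(t^2)$ at time $t$. Let $A_t$ and $Y^t$ be the resulting polynomials, and $y_j(t)$ the zeros of $Y^t$. The function $A_t^e/(Y^t)^2$ vanishes at infinity, and by \eqref{res} its residues are $O(t^2)$. Let $b_j(t)$ be the coefficient of $(z-y_j(t))^{-2}$ in its partial fraction expansion. Then
$$
R_t:=(n-\nu)\,Y^t\sum_j\frac{b_j(t)}{z-y_j(t)}
$$
is a polynomial of degree less than $n$, with $R_0=R$, and
\begin{equation}\label{wrt}
\Wr[R_t,Y^t]=(n-\nu)A_t^e+O(t^2).
\end{equation}
With dots for derivatives at $t=0$,
\begin{equation}\label{wrdot}
\Wr[\dot R,Y]+\Wr[R,\dot Y]=(n-\nu)\,eA^{e-1}\dot A .
\end{equation}
The last two terms have degree at most $n+\nu-2$. If $\dot R\ne0$, the first has degree exactly $\deg\dot R+n-1$. Hence $\deg\dot R<\nu$, and in \eqref{wrt} we may replace $R_t$ by $R+t\dot R$, which is monic of degree $\nu$.

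Evaluating \eqref{wrt} and its $z$-derivative at the zeros of this new $R_t$ gives $R_t''/R_t'=eA_t'/A_t+O(t^2)$ there. Evaluating \eqref{wrt} at the zeros of $A_t$ gives $R_t'/R_t=(Y^t)'/Y^t+O(t^2)$ there. So the forces at the free points are still $O(t^2)$ when the last layer is $R_t$. By regularity, the lower layers have zero velocity and $\dot R=0$. Then \eqref{wrdot} gives $\dot Y\in\C R$, as claimed.

\emph{Perturbation.} Choose holomorphic coordinates $(s,\eta)$ near $p^*$ in which $p(s)=(s,0)$. Let $E_\delta$ be a branch of the energy of the layers $2,\dots,N$, with last charge $c_N+\delta$. By the previous step, the Hessian of $E_0$ in $\eta$ is invertible. So $\partial_\eta E_\delta=0$ has a unique local solution $\eta(s,\delta)$, and $\eta(s,0)=0$. The solutions near $p^*$ correspond to the critical points in $s$ of
$$
\Phi(s,\delta):=E_\delta(s,\eta(s,\delta)).
$$

Let $\Delta(s)$ be the discriminant of $Y_s$. Up to terms independent of $s$,
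\begin{align*}
\Phi(s,0)&=c_N^2\log\Delta(s)-c_{N-1}c_N\log\rho(s),\\
\partial_\delta\Phi(s,0)&=2c_N\log\Delta(s)-c_{N-1}\log\rho(s).
\end{align*}
The first expression is constant, since each $p(s)$ is a critical point. Therefore
$$
\delta^{-1}\partial_s\Phi(s,\delta)\longrightarrow c_{N-1}\,\rho'(s)/\rho(s)\qquad(\delta\to0),
$$
uniformly near $s_*$. By Hurwitz's theorem, $\partial_s\Phi(\cdot,\delta)$ has isolated zeros tending to $s_*$.
\end{proof}

\subsection{Breaking the symmetry}

A \emph{symmetry} of a configuration is an isometry of $\C$, other than the identity, that maps each layer onto itself. When $P_2=z^2-1$, the only candidates are $-z$, $\bar z$ and $-\bar z$. Having no symmetry is therefore an open condition on solutions of \eqref{red}.

Call a solution of \eqref{red} with $M$ layers \emph{extendable} if $c'$ is real, $c'\notin\Sigma$, and
$$
Q_1<\dots<Q_M<0 .
$$
Since $\sum Q_k=0$, this implies $c\in\CC$.

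\begin{prop}\label{prop:step}
Take an extendable solution of type $(n_1,\dots,n_M)$, with $n_M\ge2$, and a zero $\xi$ of $P_M'$ that is fixed by no symmetry of this solution. Let $\nu\ge1$. For every large integer $e$ there is an admissible configuration without symmetries, of type
$$
(n_1,\dots,n_M,\ en_M+1-\nu).
$$
If $\nu=1$, it can be chosen extendable.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:count}, the given solution is regular and $\xi$ is a simple zero. Keep $c_2,\dots,c_M$ and put $c_{M+1}=\tau:=c_M/e$. For large $e$, Corollary~\ref{cor:light} gives a regular solution with a new layer of $\nu$ points. As $e\to\infty$, these points tend to $\xi$ and the other layers tend to the given ones. So for large $e$ this solution has no symmetries.

Apply Proposition~\ref{prop:exchange}, with $n=en_M+1-\nu$. The polynomial $R$ is the only monic one of degree less than $n$ whose Wronskian with $Y$ is proportional to $A^e$. A symmetry of $p^*$ would therefore preserve the zeros of $R$ too. Hence $p^*$ has no symmetries.

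For small $\delta>0$ we get an isolated solution near $p^*$, with last charge $\tau+\delta$. An isolated zero of a holomorphic map between spaces of equal dimension has positive local degree, so it persists under small perturbations. We may thus move the real vector $c'$ off $\Sigma$, by as little as we wish. The resulting solution is regular and has no symmetries.

It remains to check the inequalities. At $\delta=0$ the new layer adds to $W$ the quantity
$$
n\tau\big((n-1)\tau-m_M\big)=-\nu n\tau^2=O(1/e).
$$
So $c_1$ and $Q_1,\dots,Q_M$ tend to their original values as $e\to\infty$. Before the last perturbation,
$$
Q_{M+1}=(\nu-1)\tau-n\delta,\qquad Q_{M+2}=m_M-Q_{M+1}.
$$
Choose $e$ large, then $\delta$ small, and then the last perturbation smaller still. We get $Q_1<\dots<Q_{M+2}$, with $Q_{M+1}<0$ if $\nu=1$. Lemma~\ref{lem:complete} finishes the proof.
\end{proof}

\begin{thm}\label{thm:asym}
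For every $r\ge5$ there is $g_0(r)$ with the following property. For every $g\ge g_0(r)$ there is a complete embedded minimal surface of finite total curvature, with genus $g$ and $r$ ends, that is preserved by no isometry of $\R^3$ other than the identity.
\end{thm}

\begin{proof}
\emph{The initial solution.} Take the type $(1,2,7)$, with $c_3>0$ and $c_2/c_3=\kappa:=3-\varepsilon$. Consider
\begin{equation}\label{ode}
(z^2-1)y''-2\kappa zy'=14\varepsilon y .
\end{equation}
For $y=\sum a_jz^j$ it reads $(j-7)(j+2\varepsilon)a_j=(j+2)(j+1)a_{j+2}$. So there is an odd monic solution of degree $7$, holomorphic in $\varepsilon$ near $0$. At $\varepsilon=0$ it has $y'=7(z^2-1)^3$ and $y(1)=-16/5$. For small $\varepsilon$ its zeros are thus simple and different from $\pm1$. By \eqref{force} and \eqref{ode}, $P_3=y$ solves \eqref{red}.

Setting $z=1$ in \eqref{ode} gives $y'(1)=\frac{112}{15}\varepsilon+O(\varepsilon^2)$. Hence
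$$
\varepsilon^{-1}y'(1+\varepsilon^{1/3}u)\longrightarrow56u^3+\tfrac{112}{15}\qquad(\varepsilon\to0^+),
$$
locally uniformly in $u$. For small $\varepsilon>0$, then, $P_3'$ has a nonreal zero $\xi$ close to $1$. None of $-z$, $\bar z$, $-\bar z$ fixes it.

The equation $W=0$ gives $c_1/c_3=\kappa-7+21/\kappa$. Thus $(Q_1,Q_2,Q_3)/c_3\to(-3,-3,-1)$, while $(Q_2-Q_1)/c_3=14\varepsilon/\kappa>0$. Choosing $(c_2,c_3)\notin\Sigma$ with $\varepsilon>0$ small, we obtain an extendable solution to which Proposition~\ref{prop:step} applies.

\emph{Adding layers.} Let $N=r-1\ge4$. Apply Proposition~\ref{prop:step} $N-4$ times with $\nu=1$. After the first application there are no symmetries, so any zero of the derivative of the last polynomial serves as $\xi$. Now apply the proposition once more, for each $\nu\in\{1,\dots,n_{N-1}\}$. The numbers $en_{N-1}+1-\nu$ cover all large integers. So for every large $g$ we have an admissible configuration without symmetries, with $N$ layers, $|\bm n|-N=g$ and $n_N>1$.

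\emph{The surfaces.} We argue as for the example in \cite{Tr02}. The Gauss map of $M_t$ has degree $g+r-1=|\bm n|$, see \cite{JM}. For small $t$, each neck contains a closed curve, its waist, which the Gauss map sends bijectively onto the equator. So the $|\bm n|$ waists make up the whole set where the normal is horizontal.

Suppose that a nontrivial isometry preserves $M_t$, for a sequence $t\to0$. It maps vertical lines to vertical lines, so it permutes the waists and the sheets they bound. The sheets form a chain, whose order cannot be reversed because $n_1\ne n_N$. The isometry therefore preserves each end and each level of waists. It must be a reflection in a vertical plane or a rotation about a vertical axis. In the latter case, we replace it by a power whose angle lies in $[\pi/2,3\pi/2]$. A subsequence of the induced isometries of $\C$ converges to a symmetry of the configuration, which is a contradiction.
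\end{proof}

\section{Further examples}\label{sec:ex}

\begin{example}[Four ends]
For the type $(1,2,n)$, of genus $n$, we have $D(\bm n)=1$. With $c_3=1$ and $c_2=\kappa$, the last layer solves the Gegenbauer equation
$$
(z^2-1)y''-2\kappa zy'=n(n-1-2\kappa)y,
$$
and $c_1=\kappa-n+n(n-1)/(2\kappa)$. The condition $c\in\CC$ becomes
$$
\sqrt{n(n-1)/6}<\kappa<(n-1)/2 .
$$
This interval is nonempty exactly when $n\ge4$, in agreement with \eqref{range}.
\end{example}

\begin{example}[Five ends]
Let $g\ge10$, $b=\lfloor g/2\rfloor$ and $a=g+1-b$. For the type $(1,2,a,b)$, the form $W$ equals $7-9/a-16/b>0$ at $m_k=k$, and is negative at $m_k=1$. By \eqref{D}, for generic charges in $\CC\cap\{W=0\}$ there are $\binom{g-1}{b}$ admissible configurations with $P_2=z^2-1$. The number of limit configurations of five-ended surfaces thus grows at least exponentially with the genus.
\end{example}

\begin{example}[A tower of partners]
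Let $c_k=e_kc_{k+1}>0$ with integers $e_k\ge2$. Take $P_1=z$, and let $P_{k+1}$ be a generic primitive of $P_k^{e_k}$, made monic. In \eqref{force} the first two terms cancel and the third vanishes, so the configuration is balanced. Also $Q_k=-c_k$ for $k\le N$, so $c\in\CC$. Translations and the constants of integration give $N$ parameters, and the configuration is degenerate for $N\ge3$. Special charges with degenerate equilibria therefore do occur inside $\CC$.
\end{example}

\appendix

\section{Clusters of small charges}\label{app}

Consider unknowns $x\in\C^d$ and finitely many groups $\zeta_{l,1},\dots,\zeta_{l,s_l}$, subject to
\begin{equation}\label{sys}
G(x,\zeta,\tau)=0,\qquad
2\tau\sum_{j\ne i}\frac1{\zeta_{l,i}-\zeta_{l,j}}=h_l(\zeta_{l,i},x)+\tau H_{l,i}(x,\zeta,\tau),
\end{equation}
where $G$ has values in $\C^d$. Assume that $h_l(\cdot,x)$ has a simple zero $\xi_l(x)$, holomorphic in $x$ near $x^0$. Let $\xi(x)$ be the vector with entries $\zeta_{l,i}=\xi_l(x)$. The functions $G$, $h_l$ and $H_{l,i}$ are assumed holomorphic near $(x^0,\xi(x^0),0)$.

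\begin{lem}\label{lem:cluster}
Suppose that $G_0(x):=G(x,\xi(x),0)$ vanishes at $x^0$, with invertible Jacobian. Then for small $\tau\ne0$ system \eqref{sys} has a solution with invertible Jacobian, which tends to $(x^0,\xi(x^0))$ as $\tau\to0$. For each $l$, the polynomial $\prod_i(z-\zeta_{l,i})$ and its derivative have only simple zeros.
\end{lem}

\begin{proof}
Put $\tau=\varepsilon^2$ and $\zeta_{l,i}=\xi_l(x)+\varepsilon u_{l,i}$, and divide the second set of equations by $\varepsilon$. As long as the $u_{l,i}$ in each group are distinct, the new system is holomorphic at $\varepsilon=0$. There it reads
$$
G_0(x)=0,\qquad 2\sum_{j\ne i}\frac1{u_{l,i}-u_{l,j}}-\gamma_l(x)\,u_{l,i}=0,
$$
with $\gamma_l(x):=\partial_\zeta h_l(\xi_l(x),x)\ne0$.

The zeros $t_i$ of the Hermite polynomial of degree $s_l$ are real and simple, and satisfy $\sum_{j\ne i}(t_i-t_j)^{-1}=t_i$, see \cite[\S6.7]{Sz}. So $x=x^0$, $u_{l,i}=\sqrt{2/\gamma_l(x^0)}\,t_i$ is a solution. Its Jacobian is block triangular. The diagonal blocks are $G_0'(x^0)$ and $-\gamma_l(x^0)(I+L_l)$, where $L_l$ is the matrix of the nonnegative form $\sum_{i<j}(v_i-v_j)^2/(t_i-t_j)^2$. All of them are invertible, and the implicit function theorem applies.

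For $\varepsilon\ne0$, the changes of unknowns and of equations are invertible. The last assertion holds because each group is an affine image of a small perturbation of the Hermite zeros.
\end{proof}

\begin{cor}\label{cor:light}
Take a regular solution of a pinned system with last layer $P_M$, a simple zero $\xi$ of $P_M'$, and $\nu\ge1$. Let the charges depend holomorphically on $\tau$, with the given values at $\tau=0$. For small $\tau\ne0$, the pinned system with an additional layer of $\nu$ points of charge $\tau$ has a regular solution in which $P_{M+1}'$ has only simple zeros. As $\tau\to0$, the new points tend to $\xi$ and the old ones to their given positions.
\end{cor}

\begin{proof}
Since $P_M$ has simple zeros, $P_M(\xi)\ne0$. Apply Lemma~\ref{lem:cluster} with one group. Take for $x$ the old free points, for $G$ the forces at them, and $h=c_M(0)P_M'/P_M$. The second equation in \eqref{sys} is then $F_{M+1,i}/\tau=0$.
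\end{proof}

\end{document}
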